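# Airy$_\beta$ fields and the threefold way

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Airy$_\beta$ line ensemble exists for every $\beta>0$ and has one time parameter. For $\beta=1,2,4$, correlated random matrices extend it to any number of parameters. We ask how much of this structure survives at general $\beta$.

For every $\beta>0$ we construct a continuous random field on the plane whose restriction to each monotone path is the Airy$_\beta$ line ensemble. In contrast, an extension to all dimensions exists if and only if $\beta\in\{1,2,4\}$. This holds even if one prescribes only the two-point distributions of the top four curves. Thus Dyson's threefold way is forced by eigenvalue statistics, with no matrix model assumed.

The construction uses the convexity of the log-gas energy. The obstruction comes from magnifying a collision of four curves and recovering a Euclidean Jordan algebra from the limit.

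## 1. Introduction

### 1.1. Overview

Dyson [Dy] showed that symmetry singles out three classes of random matrices, with eigenvalue repulsion exponents $\beta=1,2,4$. The later history of the subject has largely erased this distinction at the level of eigenvalues. Tridiagonal models [DE], the Stochastic Airy Operator [RRV], the Dyson Brownian Motion and corners processes all exist for every $\beta>0$. Edelman's program of "ghosts and shadows" [Ed] proposes that one may compute with $\beta$-matrices as if they existed.

A recent step in this direction is the Airy$_\beta$ line ensemble $\mathcal A^\beta=\{\mathcal A^\beta_i(t)\}_{i\ge1}$. Gorin, Xu and Zhang [GXZ] constructed it for all $\beta>0$ and obtained it as the edge limit both in time and in the matrix size. See [La, HZ] for other approaches, [HXX, Xu] for universality, and [GZ] for its large-scale limit.

These works describe one-parameter families of spectra. Matrices give more. For $\beta=1,2$, Sodin [So] varied time and size together and found a limiting field on the plane, governed by the $\ell^1$ distance. For general $\beta$, the method of [GXZ] reaches only one family of monotone sections of the time-and-size process (see Remark 1.7 there). It is natural to ask whether the multi-parameter objects have general $\beta$ versions at all.

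We prove two results on this question:

- Two parameters are possible for every $\beta>0$ (Theorem 1.2).
- Arbitrarily many parameters are possible exactly when $\beta=1,2,4$ (Theorem 1.3).

The second statement assumes no symmetry, smoothness or Markov property of the field.

### 1.2. Beta ensembles and their multi-parameter extensions

The stationary Dyson Brownian Motion (DBM) is the stationary solution $\lambda_1\ge\dots\ge\lambda_n$ of
$$
d\lambda_i=\frac\beta2\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}-\frac12\lambda_i\,dt+dW_i .
$$
The equation is well posed for all $\beta>0$ [CL], and the stationary solution is reversible. Set
$$
z^n_i(t)=n^{1/6}\big(\lambda_i(tn^{-1/3})-\sqrt{2\beta n}\big).
$$
Then $dz^n=dW-\frac12\nabla V_n(z^n)\,dt$, where
$$
V_n(z)=-\beta\sum_{i<j}\log(z_i-z_j)+\sum_i v_n(z_i),\qquad v_n(z)=\tfrac12\big(n^{-1/6}z+\sqrt{2\beta n}\big)^2. \tag{1.1}
$$
This function is strongly convex on the Weyl chamber $\{z_1>\dots>z_n\}$.

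The DBM started from zero is $\sqrt\tau\,\lambda(\log\tau)$. After this change of variables, [GXZ, Theorem 1.6] states that
$$
z^n\longrightarrow\sqrt{\beta/2}\;\mathcal A^\beta\qquad(n\to\infty) \tag{1.2}
$$
in distribution, locally uniformly in time and jointly for finitely many curves. At a fixed time the limiting points are almost surely finite and distinct [RRV].

**Definition 1.1.** Let $Z$ be a stationary reversible process, and let $d\ge0$ be a symmetric function on $M\times M$. A *$Z$-field on $(M,d)$* is a family of random variables $\{X(a)\}_{a\in M}$ such that
$$
(X(a),X(b))\overset{\mathrm{law}}=\big(Z(0),Z(d(a,b))\big)\qquad\text{for all }a,b\in M.
$$
For $Z=\mathcal A^\beta$ we call it an *Airy$_\beta$ field*.

For example, let $H(a)$ be real, complex or quaternionic Hermitian Gaussian matrices whose entries have correlation $e^{-d(a,b)/2}$. Their spectra form a $\lambda$-field. Such matrices exist whenever $d$ is a squared Hilbert distance. This includes the $\ell^1$ distance on $\mathbb R^m$, which is the squared distance between the vectors $(\mathbf 1_{[0,a_i]})_{i\le m}\in L^2(\mathbb R)^m$, with oriented intervals.

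### 1.3. Existence and non-existence of Airy$_\beta$ fields

A path in $\mathbb R^2$ is *monotone* if each coordinate is monotone along it, in either direction.

**Theorem 1.2.** *For every $\beta>0$ there is a translation-invariant family of continuous random functions $X_1\ge X_2\ge\dots$ on $\mathbb R^2$ with the following property. Its restriction to any monotone path, parametrized by $\ell^1$ length, is the Airy$_\beta$ line ensemble. In particular, it is an Airy$_\beta$ field on $(\mathbb R^2,\ell^1)$.*

Our main result shows that this cannot continue in all dimensions.

**Theorem 1.3.** *For $\beta>0$ the following are equivalent:*

1. *$\beta\in\{1,2,4\}$.*
2. *An Airy$_\beta$ field exists on every Hilbert space, with $d(a,b)=\|a-b\|^2$.*
3. *An Airy$_\beta$ field exists on $(\mathbb R^m,\ell^1)$ for every $m$.*

*Moreover, if $\beta\notin\{1,2,4\}$, then there are $m\in\mathbb N$ and $\varepsilon_0>0$ such that for every $\varepsilon\in(0,\varepsilon_0)$ the finite cube $(\{0,\varepsilon\}^m,\ell^1)$ carries no $(\mathcal A^\beta_1,\dots,\mathcal A^\beta_4)$-field.*

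The same method classifies finite systems. Put
$$
\mathfrak B_2=\mathbb N,\qquad \mathfrak B_3=\{1,2,4,8\},\qquad \mathfrak B_n=\{1,2,4\}\quad(n\ge4).
$$

**Theorem 1.4.** *Let $n\ge2$, and let $\lambda$ be the stationary $n$-particle DBM. A $\lambda$-field exists on $(\mathbb R^m,\ell^1)$ for every $m$ if and only if $\beta\in\mathfrak B_n$.*

There is also a version for additions. Let $G_1,\dots,G_m$ be independent Gaussian Hermitian matrices, and let $Y(A)$ be the spectrum of $\sum_{i\in A}G_i$. The pair $(Y(A),Y(B))$ is obtained by running a DBM without confinement from zero for time $|A\cap B|$, and then continuing two conditionally independent copies for times $|A\setminus B|$ and $|B\setminus A|$. This description makes sense for every $\beta>0$.

**Theorem 1.5.** *Let $n\ge2$. Families $\{Y(A)\}_{A\subset\{1,\dots,m\}}$ of $n$-particle configurations with these pair distributions exist for every $m$ if and only if $\beta\in\mathfrak B_n$.*

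So for non-classical $\beta$ and $n\ge4$, no calculus of $\beta$-matrices can assign a joint probability law to the spectra of all partial sums. This does not contradict the positivity conjecture for $\beta$-additions (see [GM]), which concerns a single sum.

**Remark 1.6.** We do not determine the smallest $m$ in Theorem 1.3. We also do not prove that the field of Theorem 1.2 is unique, or identify it with the limit of [So] or with a limit of the multilevel DBM of [GS].

### 1.4. Methodology

The implication (1)$\Rightarrow$(2) is the familiar matrix construction, as in [So]. At the global scale, multi-parameter limits are Gaussian [Bo], so $\beta$ can only enter through a normalization and no obstruction is visible. We find the obstruction at the opposite extreme of scales.

We first magnify a near-collision of four curves. This replaces $\mathcal A^\beta$ by the four-particle DBM under its infinite invariant measure. We then symmetrize over the directions of the cube. An orthogonality computation shows that the two-point laws force a Markov property in each unused direction. It follows that symmetric polynomials of the particles are polynomials on the cube, whose leading coefficients live on a finite-dimensional Euclidean space. That space turns out to be a Jordan algebra.

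The last step is close to the classification of isoparametric submanifolds by Cartan [Ca] and Thorbergsson [Th]; we use the older theorem of Jordan, von Neumann and Wigner [JNW]. Those results start from a given finite-dimensional structure, and our task is to produce one from two-point distributions. Extracting such structure from exchangeability is in the spirit of [Ka].

For Theorem 1.2 we fill in one small square and then tile the plane by Pickard's procedure [Pi]. The square comes from a Dirichlet form modeled on the Ornstein–Uhlenbeck form on path space [DR] and the damped gradient of [FM].

**Notations.** We fix $\beta>0$. The constants $C,c>0$ may change from line to line. We write $\mathsf V(y)=\prod_{i<j}|y_i-y_j|$.

## 2. Fields on the plane

Let $x$ be a stationary reversible Markov process. A *$\delta$-square* for $x$ is a random labeling of the four corners of a square with the following property: each triple consisting of a corner and its two neighbors, with the corner in the middle, is distributed as $(x(0),x(\delta),x(2\delta))$.

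### 2.1. One square

**Proposition 2.1.** *For all $n$ and $\delta>0$, the process $z^n$ has a $\delta$-square.*

*Proof.* *Step 1: smooth potentials.* Let $V:\mathbb R^n\to\mathbb R$ be smooth, with bounded derivatives of order at least two and $\operatorname{Hess}V\ge c>0$. Let $x$ be the stationary solution of $dx=dW-\frac12\nabla V\,dt$, with one-time law $\pi$, generator $\mathcal L$ and semigroup $S_t$.

The Jacobian of the flow solves $\dot J=-\frac12\operatorname{Hess}V(x(t))\,J$ with $J(0)=I$, so $\|J(\delta)\|\le e^{-c\delta/2}<1$. Let $\nu$ be the law of $(x_0,x_1)=(x(0),x(\delta))$, and put
$$
U(x_0,x_1)=\mathbb E[J(\delta)\mid x_0,x_1].
$$
Reversing the path transposes $J(\delta)$, hence $U(x_1,x_0)=U(x_0,x_1)^{T}$. For smooth $F$ with bounded derivatives, differentiating the flow gives
$$
\nabla\,\mathbb E[F(x_0,x_1)\mid x_0]=\mathbb E[\nabla_0F+U^T\nabla_1F\mid x_0]. \tag{2.1}
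$$

On $L^2(\nu)$ consider the form
$$
\mathcal E(F,G)=\frac12\int\big(\nabla_0F\cdot\nabla_0G+\nabla_1F\cdot\nabla_1G+\nabla_1F\cdot U\nabla_0G+\nabla_1G\cdot U\nabla_0F\big)\,d\nu .
$$
Since $\|U\|\le e^{-c\delta/2}$, it is comparable to the standard gradient form of $\nu$, which has a smooth positive density. Its closure is therefore a conservative Dirichlet form. Let $T_t$ be the associated symmetric Markov semigroup.

For $g\in C_c^\infty(\mathbb R^n)$, equation (2.1) gives
$$
\mathcal E(F,g(x_0))=\frac12\int\nabla g\cdot\nabla\mathbb E[F\mid x_0]\,d\pi=-\int F\,(\mathcal Lg)(x_0)\,d\nu .
$$
As $C_c^\infty$ is a core for $\mathcal L$, we conclude that $T_t[g(x_0)]=(S_tg)(x_0)$. By reversal, the same holds for $x_1$.

Sample the bottom side $(x_0,x_1)$ from $\nu$, and then the top side $(x_0',x_1')$ from $T_\delta$. Given the bottom side, $x_i'$ has law $S_\delta(x_i,\cdot)$. This is the required property at the two bottom corners. The symmetry of $T_\delta$ gives it at the two top corners.

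*Step 2: the log-gas.* In (1.1), replace $-\log u$ by smooth convex functions that agree with it for $u\ge\eta$ and are quadratic for $u\le0$, increasing to $+\infty$ on $u\le0$ as $\eta\to0$. Step 1 applies to the resulting potentials.

Their Gibbs measures are log-concave and converge to that of $V_n$. By the stability theorem of [ASZ], weak convergence of log-concave invariant measures implies convergence of the finite-dimensional distributions of the stationary diffusions. The squares are tight, and any limit point is a $\delta$-square for $z^n$. $\square$

### 2.2. Tiling the plane

The next lemma is the argument of [Pi].

**Lemma 2.2.** *If $x$ has a $\delta$-square, then there is a translation-invariant field on $\mathbb Z^2$ whose restriction to each monotone nearest-neighbor path is distributed as $(x(0),x(\delta),x(2\delta),\dots)$.*

*Proof.* Let $S$ be the time-$\delta$ transition kernel. Place a stationary $S$-chain along the boundary of the quadrant $\mathbb Z_{\ge0}^2$. Fill the quadrant cell by cell, sampling each north-east corner from its conditional law in the square given the other three corners.

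Filling a cell replaces the south-west corner of a down-right staircase by the north-east corner. The triples at both corners are $S$-chains, so this preserves the law of the staircase. Hence every down-right path is a stationary $S$-chain. It follows that all shifted quadrants have the same law, and the field extends to a translation-invariant one on $\mathbb Z^2$.

For up-right paths, we claim that, given the rectangle $[0,i]\times[0,j]$, the value $X(i+1,j)$ has law $S(X(i,j),\cdot)$. This is clear for $j=0$. Assume it for $j-1$.

Given $[0,i]\times[0,j-1]$, the top row of the larger rectangle is independent of $X(i+1,j-1)$. So, given the larger rectangle, $X(i+1,j-1)$ still has law $S(X(i,j-1),\cdot)$. By the property at the south-west corner, this is its conditional law in the square given the west side. Therefore $X(i+1,j)$ also has its conditional law in the square given the west side. By the property at the north-west corner, that law is $S(X(i,j),\cdot)$.

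Vertical steps are treated in the same way, and the remaining two directions follow by reversibility. $\square$

*Proof of Theorem 1.2.* Apply Proposition 2.1 and Lemma 2.2 to $z^n$ with $\delta=2^{-n}$, and place the field on $\delta\mathbb Z^2$. By (1.2), its values at dyadic points are tight. A subsequential limit, multiplied by $\sqrt{2/\beta}$, is invariant under dyadic translations. It has the law of $\mathcal A^\beta$ along every finite monotone sequence of dyadic points.

Write the equation for $z^n$ on $[0,t]$ forward and backward in time, and subtract. The drifts cancel, so $z_i^n(t)-z_i^n(0)$ is half the difference of two Brownian increments. Hence the limiting field satisfies
$$
\mathbb E|X_i(a)-X_i(b)|^p\le C_p\|a-b\|_1^{p/2}\qquad(p\ge1).
$$
Kolmogorov's criterion extends it continuously to $\mathbb R^2$. The stated properties extend by continuity. $\square$

## 3. Scaling limit at a multiple collision

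Fix $r\ge2$ and define the centered chamber
$$
\mathfrak a=\Big\{y\in\mathbb R^r:\ y_1\ge\dots\ge y_r,\ \sum_i y_i=0\Big\}.
$$
For a configuration $z$, let $y(z)\in\mathfrak a$ be its top $r$ points minus their average.

Let $P_t$ be the semigroup of the $r$-particle DBM without confinement, and let $P^\circ_t$ be its projection to $\mathfrak a$. The latter is reversible for $\mathfrak m(dy)=\mathsf V(y)^\beta dy$. This measure is homogeneous of degree $\kappa=r-1+\beta r(r-1)/2$.

**Proposition 3.1.** *Let $Z$ be either $\sqrt{\beta/2}\,\mathcal A^\beta$, or $z^n$ with $n\ge r$ fixed. There is $c_*>0$ such that for every $t\ge0$, $f\in C_c(\mathfrak a)$ and bounded Lipschitz $g$,*
$$
\lim_{\varepsilon\to0}\varepsilon^{-\kappa}\,\mathbb E\Big[f\Big(\frac{y(Z(0))}{\varepsilon}\Big)\,g\Big(\frac{y(Z(\varepsilon^2t))}{\varepsilon}\Big)\Big]=c_*\int f\,P^\circ_tg\;d\mathfrak m .
$$

*Proof.* We prove estimates for $z^n$ that are uniform in large $n$. For fixed $n$ the proof is the same. Define the random convex function
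$$
u(z)=v_n(z)-\beta\sum_{j>r}\log(z-z_j),
$$
with $u(z)=+\infty$ for $z\le z_{r+1}$.

*Step 1: the density near a collision.* The law of $y(z^n)$ is $w_n\,\mathfrak m$. Here $w_n(y)$ is the integral of $\exp(-\sum_{i\le r}u(s+y_i))$ over $s\in\mathbb R$ and over the lower particles, taken with their own log-gas weight.

This formula defines a permutation-invariant function on the whole hyperplane $\sum y_i=0$. It is log-concave by Prékopa's theorem, so it is maximal at $0$.

The limiting points in (1.2) are distinct. Hence there is a compact subset of the interior of $\mathfrak a$ that, for all large $n$, contains a point where $w_n\ge c$. The convex hull of the permutations of this point contains a fixed ball $\{|y|\le2\rho\}$, and $w_n\ge c$ on that ball.

Consequently $w_n\ge\sqrt{c\,w_n(0)}$ on $\{|y|\le\rho\}$. The total mass is one, so $w_n(0)\le C$. The concave functions $\log w_n$ are thus uniformly bounded on $\{|y|\le 2\rho\}$, and
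$$
|\nabla\log w_n|\le C\quad\text{on }\{|y|\le\rho\}. \tag{3.1}
$$
By (1.2), they converge uniformly there. Put $c_*=\lim w_n(0)$.

*Step 2: the force from the other particles.* The process $y(t)=y(z^n(t))$ solves the equation of $P^\circ$ with the additional drift
$$
b_i=-\frac12\Big(u'(z_i)-\frac1r\sum_{j\le r}u'(z_j)\Big).
$$
Since $u'$ is increasing,
$$
-\langle b,y\rangle=\frac1{2r}\sum_{i<j\le r}\big(u'(z_i)-u'(z_j)\big)(y_i-y_j)\ge c\,|b|\,|y| . \tag{3.2}
$$
Differentiating $w_n$ along rays gives $2\,\mathbb E[\langle b,y\rangle\mid y]=\langle y,\nabla\log w_n(y)\rangle$. With (3.1) and (3.2), this yields
$$
\mathbb E[\,|b|\mid y\,]\le C\qquad\text{for }|y|\le\rho. \tag{3.3}
$$

*Step 3: coupling.* Let $\tilde y$ be the $P^\circ$-process with the same initial value and the same noise. Since $-\log\mathsf V$ is convex on $\mathfrak a$,
$$
|y(s)-\tilde y(s)|\le\int_0^s|b|\,ds'.
$$
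By (3.2), $d|y|^2\le\kappa\,ds+2\langle y,dW\rangle$. Therefore, given any initial state with $y(0)/\varepsilon\in\operatorname{supp}f$, the probability that $|y|$ exceeds $\varepsilon R$ before time $\varepsilon^2t$ is at most $C/R^2$.

For $\varepsilon R\le\rho$, stationarity and (3.3) give
$$
\mathbb E\int_0^{\varepsilon^2t}|b|\,\mathbf 1_{|y|\le\varepsilon R}\,ds\le C\varepsilon^2(\varepsilon R)^\kappa .
$$
Hence replacing $y(\varepsilon^2t)$ by $\tilde y(\varepsilon^2t)$ changes the normalized expectation in the proposition by at most $CR^{-2}+C\varepsilon R^\kappa$. By scale invariance, after this replacement it equals
$$
\int f(y)\,P_t^\circ g(y)\,w_n(\varepsilon y)\,\mathfrak m(dy).
$$
Let $n\to\infty$, then $\varepsilon\to0$, and then $R\to\infty$. $\square$

## 4. Spectra indexed by finite sets

Let $\mathcal R$ be the algebra of symmetric polynomials in $y_1,\dots,y_r$. On $\mathcal R$ we have $P_t=e^{tL/2}$, where
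$$
L=\sum_i\partial_i^2+\beta\sum_{i<j}\frac{\partial_i-\partial_j}{y_i-y_j}.
$$
This operator lowers degrees by two. Write $Q=|y|^2$ and $\Gamma(f,g)=\nabla f\cdot\nabla g$. Then
$$
L(fg)=f\,Lg+g\,Lf+2\Gamma(f,g),\qquad LQ=2D,\qquad D=r+\tfrac{\beta r(r-1)}2.
$$

Consider random $r$-particle configurations $Y(A)$ indexed by the finite subsets $A\subset\mathbb N$. Let $\mathcal F_S=\sigma(Y(A):A\subset S)$. We call the family *admissible* if:

- its law is invariant under finite permutations of $\mathbb N$;
- $Y(\varnothing)$ has all moments finite;
- for finite sets $A\subset S$ and $B$ with $B\cap S=\varnothing$, and for bounded measurable $\varphi$,
$$
\mathbb E[\varphi(Y(A\cup B))\mid\mathcal F_S]=(P_{|B|}\varphi)(Y(A)). \tag{4.1}
$$

In this case every $Y(A)$ has all moments finite, and (4.1) extends to $\varphi\in\mathcal R$.

**Proposition 4.1.** *If an admissible family exists, then $D$ is an integer. Moreover, there is a unital, degree-preserving algebra homomorphism $f\mapsto F_f$ from $\mathcal R$ to the polynomials on $\mathbb R^D$ such that*
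$$
F_Q(x)=|x|^2,\qquad \Delta F_f=F_{Lf}\quad\text{for all }f\in\mathcal R. \tag{4.2}
$$

The rest of this section proves the proposition. Write $f[A]=f(Y(A))$. For $K\cap A=\varnothing$, put
$$
\nabla_Kf[A]=\sum_{B\subset K}(-1)^{|K\setminus B|}f[A\cup B].
$$
If $A\subset S$ and $B,B'$ are disjoint from $S$, then three applications of (4.1) give
$$
\mathbb E\big[f[A\cup B]\,g[A\cup B']\mid\mathcal F_S\big]=\big(P_c(P_{s-c}f\cdot P_{s'-c}g)\big)[A], \tag{4.3}
$$
where $s=|B|$, $s'=|B'|$ and $c=|B\cap B'|$.

The right-hand side is a polynomial in $(s,s',c)$. Its terms of total degree $j$ have degree at most $\deg f+\deg g-2j$ in $y$.

### 4.1. Polynomiality on the cube

**Lemma 4.2.** *If $\deg f\le k$ and $|K|>k$, then $\nabla_Kf[\varnothing]=0$ almost surely.*

*Proof.* We have
$$
\mathbb E(\nabla_Kf[\varnothing])^2=\sum_{B,B'\subset K}(-1)^{|B|+|B'|}\,\mathbb E\big[f[B]f[B']\big].
$$
By (4.3), the last expectation is a polynomial of total degree at most $k$ in $(s,s',c)$.

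Put $u_l=\mathbf 1_B(l)$ and $u_l'=\mathbf 1_{B'}(l)$, so that $s=\sum u_l$, $s'=\sum u_l'$ and $c=\sum u_lu_l'$. Each resulting monomial involves at most $k$ indices $l$. The alternating sum over an index that it does not involve is zero. $\square$

Thus $A\mapsto f[A]$ is a polynomial of degree at most $k$ in the indicator of $A$. For $f$ homogeneous of degree $k$, denote its leading coefficients by
$$
T_f(I)=\nabla_If[\varnothing],\qquad |I|=k.
$$
They have all moments finite, and their law does not depend on $I$. Comparing leading coefficients in a product gives
$$
T_{fg}(I)=\sum_{J\subset I,\ |J|=\deg f}T_f(J)\,T_g(I\setminus J). \tag{4.4}
$$

### 4.2. Averaging over unused directions

**Lemma 4.3.** *Let $f$ be homogeneous of degree $k$. Fix a finite set $I$, and let $\operatorname{Av}$ denote the average over $l$, or over distinct $l,l'$, in $\{1,\dots,N\}\setminus I$. As $N\to\infty$, in $L^2$,*
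$$
\operatorname{Av}\sum_{i\in I}T_Q(\{i,l\})\,T_f\big((I\setminus\{i\})\cup\{l\}\big)\to2k\,T_f(I)\qquad\text{if }|I|=k, \tag{4.5}
$$
$$
\operatorname{Av}\,T_Q(\{l,l'\})\,T_f(I\cup\{l,l'\})\to2\,T_{Lf}(I)\qquad\text{if }|I|=k-2. \tag{4.6}
$$

*Proof.* Let $A\subset I$, and let $K$ be disjoint from $I$ with $|K|=j\in\{1,2\}$. Set
$$
Z_K[A]=\nabla_KQ[A]\,\nabla_Kf[A].
$$
By (4.3), there is $R_j\in\mathcal R$ such that $\mathbb E[Z_K[A]\mid\mathcal F_S]=R_j[A]$ for every finite $S\supset I$ disjoint from $K$. The variables $Z_K[A]-R_j[A]$ are therefore orthogonal for disjoint $K$. Hence
$$
\operatorname{Av}Z_K[A]\to R_j[A]\quad\text{in }L^2. \tag{4.7}
$$

We now find the leading part of $R_j$. The alternating sum defining $R_j$ retains only monomials containing all of the variables $u_l,u_l'$ with $l\in K$. This requires total degree at least $j$ in $(s,s',c)$. In total degree exactly $j$, only $c^j$ contributes, and it does so with multiplicity $j!$. Up to terms of lower degree in $y$, we therefore have
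$$
R_j=\partial_c^j\big|_{c=0}\,P_c(P_{-c}Q\cdot P_{-c}f).
$$
Euler's identity gives $\Gamma(Q,f)=2kf$, and $LQ$ is constant. The leading parts are thus
$$
R_1:\quad \Gamma(Q,f)=2kf,
$$
$$
R_2:\quad \tfrac12L\Gamma(Q,f)-\tfrac12\Gamma(LQ,f)-\tfrac12\Gamma(Q,Lf)=2Lf .
$$

Apply $\nabla_I$ at $A=\varnothing$ to (4.7). By Lemma 4.2, the lower-degree terms of $R_j$ disappear. The functions $\nabla_KQ[A]$ and $\nabla_Kf[A]$ have degrees at most $2-j$ and $k-j$ in the indicator of $A$. The leading coefficient of their product is the expression averaged in (4.5) or (4.6). $\square$

### 4.3. Proof of Proposition 4.1

*Step 1: approximate identities.* Equip polynomials with the norm
$$
\Big\|\sum c_\alpha x^\alpha\Big\|^2=\sum\alpha!\,c_\alpha^2.
$$
In degree $k$, this is $\sqrt{k!}$ times the Hilbert–Schmidt norm of the associated symmetric tensor. It is orthogonally invariant. In bounded degree, products and contractions of two tensors are bounded bilinear maps, with constants independent of the dimension.

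For $f$ homogeneous of degree $k$, define a random polynomial on $\mathbb R^N$ by
$$
F^N_f(x)=N^{-k/2}\sum_{I\subset\{1,\dots,N\},\ |I|=k}T_f(I)\prod_{i\in I}x_i .
$$
Then $\mathbb E\|F_f^N\|^2$ is bounded in $N$. We claim that the norms of the following three polynomials tend to zero in mean square:
$$
F^N_{fg}-F_f^NF_g^N, \tag{4.8}
$$
$$
\nabla F_Q^N\cdot\nabla F_f^N-2kF_f^N, \tag{4.9}
$$
$$
\langle\operatorname{Hess}F_Q^N,\operatorname{Hess}F_f^N\rangle_{\rm HS}-2F^N_{Lf}. \tag{4.10}
$$

Indeed, if one of them has degree $q$, then each of its coefficients is $N^{-q/2}$ times a variable bounded in $L^2$. There are only $O(N^{q-1})$ monomials with a repeated variable, so these contribute $O(1/N)$ to the expected squared norm. For the remaining monomials, the claim follows from (4.4), (4.5) and (4.6), respectively. The convergence is uniform in $I$ by permutation invariance.

Pass to a subsequence on which these limits hold almost surely for a homogeneous basis of $\mathcal R$. By Fatou's lemma, we may fix a realization and a further subsequence on which the norms $\|F_f^N\|$ are bounded for a finite set of generators of $\mathcal R$. By (4.8), they are then bounded for every $f$.

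*Step 2: a projection of rank $D$.* Let $M_N=\frac12\operatorname{Hess}F_Q^N$, a symmetric matrix. Taking $f=Q$ in (4.9) and (4.10) gives
$$
\|M_N^2-M_N\|_{\rm HS}\to0,\qquad\|M_N\|^2_{\rm HS}\to D .
$$
Each eigenvalue $\mu$ lies within $2|\mu^2-\mu|$ of $\{0,1\}$. Rounding the eigenvalues produces orthogonal projections $\Pi_N$ with $\|M_N-\Pi_N\|_{\rm HS}\to0$. Their ranks converge to $D$. So $D$ is an integer, and eventually $\operatorname{rank}\Pi_N=D$.

*Step 3: passing to the limit.* By (4.9),
$$
\big\|\langle\Pi_Nx,\nabla\rangle F_f^N-kF_f^N\big\|\to0.
$$
On homogeneous polynomials of degree $k$, the operator $\langle\Pi_Nx,\nabla\rangle$ is self-adjoint with eigenvalues in $\{0,\dots,k\}$. Its eigenspace for $k$ consists of the polynomials in $\Pi_Nx$. Therefore $\|F_f^N-F_f^N\circ\Pi_N\|\to0$.

Identify the range of $\Pi_N$ isometrically with $\mathbb R^D$, and take a subsequence on which all the restrictions of the $F_f^N$ converge. The limits $F_f$ are multiplicative by (4.8). We have $F_Q=|x|^2$ by Step 2, and (4.10) becomes $2\Delta F_f=2F_{Lf}$. $\square$

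## 5. Identification of the algebra

We use the following classical results; see [JNW] and [FK, Chapters IV–V].

**Theorem 5.1 (Jordan, von Neumann, Wigner).** *Consider a finite-dimensional real algebra that is commutative and power-associative, and in which a sum of nonzero squares is never zero. Then it is a Euclidean Jordan algebra.*

*Let $c_1,\dots,c_r$ be a Jordan frame, that is, a complete system of orthogonal primitive idempotents. The algebra is the direct sum of the lines $\mathbb Rc_i$ and the Peirce spaces*
$$
E_{ij}=\{v:\ c_i\circ v=c_j\circ v=v/2\},\qquad i<j.
$$
*If $r\ge2$ and all $E_{ij}$ are nonzero, then the algebra is simple and the $E_{ij}$ have a common dimension, which belongs to $\mathfrak B_r$. Every element of $\mathfrak B_r$ occurs.*

**Proposition 5.2.** *If a homomorphism as in Proposition 4.1 exists, then $\beta\in\mathfrak B_r$.*

*Proof.* *Step 1: eigenvalues.* For $x\in\mathbb R^D$, the map $f\mapsto F_f(x)$ is a character of $\mathcal R$. So there is an unordered tuple $\lambda(x)\in\mathbb C^r$ with $F_f(x)=f(\lambda(x))$. Write $p_k(x)=\sum_i\lambda_i(x)^k$.

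Applying (4.2) to products gives $\nabla F_f\cdot\nabla F_g=F_{\Gamma(f,g)}$. In particular,
$$
\Big\langle\frac{\nabla p_{k+1}}{k+1},\frac{\nabla p_{l+1}}{l+1}\Big\rangle=p_{k+l},\qquad k,l\ge0. \tag{5.1}
$$
The Hankel matrix $(p_{k+l})$ is thus positive semidefinite. By Hermite's criterion, all $\lambda_i(x)$ are real.

For $f=\mathsf V^2$, we have $(e^{\Delta/2}F_f)(0)=(P_1f)(0)>0$, so $F_f\not\equiv0$. Hence the $\lambda_i$ are distinct on a dense open set $\Omega$. Arrange them in decreasing order; they are smooth on $\Omega$.

Put $c_i=\nabla\lambda_i$. Since the Vandermonde matrix is invertible, (5.1) and (4.2) give
$$
\langle c_i,c_j\rangle=\delta_{ij},\qquad\Delta\lambda_i=\sum_{j\ne i}\frac{\beta}{\lambda_i-\lambda_j}\qquad\text{on }\Omega. \tag{5.2}
$$
Differentiating $p_2=|x|^2$ gives $x=\sum\lambda_ic_i$.

*Step 2: flats.* Fix $x\in\Omega$ and $\mu\in\mathbb R^r$. The gradient of $\sum\mu_i\lambda_i$ has constant length, so its integral curves are straight lines traversed at constant speed. Along them, $\lambda_j$ changes at rate $\mu_j$. Therefore
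$$
\lambda\Big(x+\sum\mu_ic_i(x)\Big)=\lambda(x)+\mu\qquad\text{for small }\mu.
$$
At such points, the derivative of $\lambda_i$ in the unit direction $c_i(x)$ equals $1$, while $|\nabla\lambda_i|=1$. It follows that the $c_i$ are constant near $x$ on the flat $\operatorname{span}(c_1(x),\dots,c_r(x))$.

*Step 3: the product.* Define a commutative bilinear product on $\mathbb R^D$ by polarizing
$$
x\circ x=\tfrac13\nabla p_3(x).
$$
The form $\langle x\circ x',x''\rangle$ is symmetric in its three arguments. On $\Omega$ we have $x\circ x=\sum\lambda_i^2c_i$. By Step 2, this identity holds with fixed $c_i$ and with $\lambda$ ranging over an open set. Hence
$$
c_i\circ c_j=\delta_{ij}c_i.
$$
Every $x\in\Omega$ therefore lies in an associative subalgebra. By density, the algebra is power-associative.

The constant vector $e=\nabla p_1=\sum c_i$ is a unit, and $\langle x\circ x,e\rangle=|x|^2$ by (5.1). So Theorem 5.1 applies. Elements of $\Omega$ have minimal polynomials of degree $r$. Thus the algebra has rank $r$, and $c_1,\dots,c_r$ is a Jordan frame.

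*Step 4: Peirce dimensions.* Let $v\in E_{ij}$; it is orthogonal to all $c_l$. Using $x^{k+1}=x\circ x^k$ and induction, the derivative of $x^k$ in the direction $v$ is
$$
\frac{\lambda_i^k-\lambda_j^k}{\lambda_i-\lambda_j}\,v.
$$
Since $x^k=\sum_l\lambda_l^kc_l$, this derivative also equals $\sum_l\lambda_l^k(\operatorname{Hess}\lambda_l)v$. Comparing the two expressions for $k=0,\dots,r-1$, we get
$$
(\operatorname{Hess}\lambda_l)v=\frac{\delta_{li}-\delta_{lj}}{\lambda_i-\lambda_j}\,v .
$$
By Step 2, the Hessians annihilate the $c_j$. Taking traces, with $E_{ji}=E_{ij}$, gives
$$
\Delta\lambda_i=\sum_{j\ne i}\frac{\dim E_{ij}}{\lambda_i-\lambda_j}. \tag{5.3}
$$
Compare (5.2) and (5.3) as $x$ varies in its flat. This yields $\dim E_{ij}=\beta$ for all $i\ne j$. Theorem 5.1 now gives $\beta\in\mathfrak B_r$. $\square$

## 6. Proofs of Theorems 1.3, 1.4 and 1.5

### 6.1. Existence

Let $\beta\in\mathfrak B_n$. Take a simple Euclidean Jordan algebra of rank $n$ with Peirce dimension $\beta$, with the trace inner product. For $\beta=1,2,4$, this can be the space of Hermitian matrices over $\mathbb R$, $\mathbb C$ or $\mathbb H$.

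By (5.3) and Itô's formula, the eigenvalues of Brownian motion in this algebra form the DBM without confinement. The eigenvalues of the Ornstein–Uhlenbeck process form the stationary DBM. Partial sums of independent standard Gaussian elements give existence in Theorem 1.5.

For a squared Hilbert distance $d$, take the algebra-valued Gaussian field with covariance $e^{-d(a,b)/2}$ times the identity. Its eigenvalues form a $\lambda$-field. This gives existence in Theorem 1.4.

For $\beta\in\{1,2,4\}$, replace $d$ by $n^{-1/3}d$ and rescale the eigenvalues as in (1.2). All finite-dimensional distributions are tight. Their limits along an ultrafilter on $n$ are consistent and, after multiplication by $\sqrt{2/\beta}$, define an Airy$_\beta$ field. This proves (1)$\Rightarrow$(2) in Theorem 1.3. The embedding in Section 1.2 gives (2)$\Rightarrow$(3).

### 6.2. Non-existence

*Proof of necessity in Theorems 1.3 and 1.4.* Take $Z=\sqrt{\beta/2}\,\mathcal A^\beta$ and $r=4$, or $Z=z^n$ and $r=n$. Suppose that for every $m$ there is a sequence $\varepsilon\to0$ along which a $(Z_1,\dots,Z_r)$-field $X$ exists on $\{0,\varepsilon^2\}^m$. We will show that $\beta\in\mathfrak B_r$. This proves the remaining assertions of both theorems.

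*Step 1: magnification.* Identify the vertices of the cube with the sets $A\subset\{1,\dots,m\}$. Consider the measure
$$
c_*^{-1}\varepsilon^{-\kappa}\operatorname{Law}\big(\{y(X(A))/\varepsilon\}_A\big).
$$
By Proposition 3.1, these measures are locally bounded as $\varepsilon\to0$. The same proposition rules out loss of mass: when one coordinate is confined to a compact set, the mass on which another coordinate leaves a large ball is uniformly small.

A vague subsequential limit $\mu_m$ therefore has the pair marginals
$$
\mu_m\big(Y(A)\in dy,\ Y(B)\in dy'\big)=\mathfrak m(dy)\,P^\circ_{|A\triangle B|}(y,dy'). \tag{6.1}
$$

*Step 2: symmetrization.* Average $\mu_m$ over permutations of $\{1,\dots,m\}$. This preserves (6.1).

Let $\varpi(y)=Ce^{-|y|^2}$ be normalized so that $\int\varpi\,d\mathfrak m=1$. The marginal of each $Y(A)$ under the probability measure $\varpi(Y(\varnothing))\mu_m$ does not depend on $m$. Along a subsequence, these measures converge to a permutation-invariant law $\mathbb P$ of a family indexed by all finite subsets of $\mathbb N$.

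Set $\mu=\varpi(Y(\varnothing))^{-1}\mathbb P$. As in Step 1 no mass is lost, so $\mu$ satisfies (6.1).

*Step 3: the Markov property.* Fix $A\subset S$ and $k\ge1$. Let $B_1,B_2,\dots$ be pairwise disjoint sets of size $k$, all disjoint from $S$. For $\varphi\in C_c(\mathfrak a)$, define
$$
\xi_j=\varphi(Y(A\cup B_j))-(P_k^\circ\varphi)(Y(A)).
$$
These variables have the same finite norm in $L^2(\mu)$. For $i\ne j$, the sets $A\cup B_i$ and $A\cup B_j$ are at distance $2k$. By (6.1) and reversibility,
$$
\int\xi_i\xi_j\,d\mu=\langle\varphi,P^\circ_{2k}\varphi\rangle_{\mathfrak m}-2\|P^\circ_k\varphi\|_{\mathfrak m}^2+\|P^\circ_k\varphi\|_{\mathfrak m}^2=0 .
$$

Let $G$ be bounded and $\mathcal F_S$-measurable. Then $G\,\varpi(Y(\varnothing))\in L^2(\mu)$. By permutation invariance, its inner product with $\xi_j$ does not depend on $j$. By Bessel's inequality, this inner product is zero. This is (4.1) under $\mathbb P$, with $P^\circ$ in place of $P$.

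*Step 4: conclusion.* Restore the center of mass by adding $r^{-1/2}\sum_{i\in A}\gamma_i$ to every coordinate of $Y(A)$. Here the $\gamma_i$ are standard Gaussians, independent of each other and of $Y$. The resulting family is admissible. Propositions 4.1 and 5.2 give $\beta\in\mathfrak B_r$. $\square$

*Proof of necessity in Theorem 1.5.* Take $r=n$. Average the given families over permutations, and pass to a subsequential limit as $m\to\infty$. The pair distributions are preserved, and $Y(\varnothing)=0$.

Define $\xi_j$ as in Step 3, with $P$ in place of $P^\circ$. For $i\ne j$, the pair $\big(Y(A\cup B_i),Y(A\cup B_j)\big)$ branches at time $|A|$. Each of the four terms in the expansion of $\mathbb E[\xi_i\xi_j]$ is therefore $\pm\mathbb E[(P_k\varphi)(Y(A))^2]$, and they cancel.

The argument of Step 3 gives (4.1), so the family is admissible. Propositions 4.1 and 5.2 give $\beta\in\mathfrak B_n$. $\square$

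## References

[ASZ] L. Ambrosio, G. Savaré, L. Zambotti, Existence and stability for Fokker–Planck equations with log-concave reference measure, *Probab. Theory Related Fields* 145 (2009).

[Bo] A. Borodin, CLT for spectra of submatrices of Wigner random matrices, *Mosc. Math. J.* 14 (2014).

[Ca] É. Cartan, Sur des familles remarquables d'hypersurfaces isoparamétriques dans les espaces sphériques, *Math. Z.* 45 (1939).

[CL] E. Cépa, D. Lépingle, Diffusing particles with electrostatic repulsion, *Probab. Theory Related Fields* 107 (1997).

[DE] I. Dumitriu, A. Edelman, Matrix models for beta ensembles, *J. Math. Phys.* 43 (2002).

[DR] B. Driver, M. Röckner, Construction of diffusions on path and loop spaces of compact Riemannian manifolds, *C. R. Acad. Sci. Paris* 315 (1992).

[Dy] F. Dyson, The threefold way, *J. Math. Phys.* 3 (1962).

[Ed] A. Edelman, The random matrix technique of ghosts and shadows, *Markov Process. Related Fields* 16 (2010).

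[FK] J. Faraut, A. Korányi, *Analysis on Symmetric Cones*, Oxford University Press, 1994.

[FM] S. Fang, P. Malliavin, Stochastic analysis on the path space of a Riemannian manifold I, *J. Funct. Anal.* 118 (1993).

[GM] V. Gorin, A. Marcus, Crystallization of random matrix orbits, *Int. Math. Res. Not.* (2020).

[GS] V. Gorin, M. Shkolnikov, Multilevel Dyson Brownian motions via Jack polynomials, *Probab. Theory Related Fields* 163 (2015).

[GXZ] V. Gorin, J. Xu, L. Zhang, Airy$_\beta$ line ensemble and its Laplace transform, arXiv:2411.10829.

[GZ] V. Gorin, L. Zhang, Gaussian free field limit for the Airy$_\beta$ line ensemble, arXiv:2611.05852.

[HXX] J. Huang, S. Xu, Y. Xu, Dynamical edge universality and the Airy$_\beta$ line ensemble, arXiv:2611.25364.

[HZ] J. Huang, L. Zhang, A convergence framework for Airy$_\beta$ line ensemble via pole evolution, arXiv:2411.10586.

[JNW] P. Jordan, J. von Neumann, E. Wigner, On an algebraic generalization of the quantum mechanical formalism, *Ann. of Math.* 35 (1934).

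[Ka] O. Kallenberg, *Probabilistic Symmetries and Invariance Principles*, Springer, 2005.

[La] B. Landon, Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$, arXiv:2009.11176.

[Pi] D. Pickard, Unilateral Markov fields, *Adv. Appl. Probab.* 12 (1980).

[RRV] J. Ramírez, B. Rider, B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).

[So] S. Sodin, A limit theorem at the spectral edge for corners of time-dependent Wigner matrices, *Int. Math. Res. Not.* (2015).

[Th] G. Thorbergsson, Isoparametric foliations and their buildings, *Ann. of Math.* 133 (1991).

[Xu] J. Xu, Airy limit for the Jack process and topological expansion, arXiv:2609.03532.
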